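\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\partname}{Chapter}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

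\title{Ricci limit spaces are ultralimits of convex Einstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the measured limits of compact Einstein manifolds with strictly convex boundary: they are exactly the measured limits of closed manifolds with a lower Ricci bound. More precisely, for every integer \(N\geq n+2\), a closed weighted \(n\)-manifold satisfies \(\CD(K,N)\) if and only if it is a measured Gromov--Hausdorff limit of such Einstein manifolds of dimension \(N\), with Einstein constants tending to \(K\). Likewise, every smooth super Ricci flow on a closed manifold is a limit of convex domains in Ricci flows. If the dimension may diverge, the boundary can be removed at the price of a small error. For instance, the conditions \(|\Ric|\leq1\) and \(\Ric\geq-1\) on closed manifolds have the same closure. As a byproduct we obtain K\"ahler--Einstein orbifolds with \(\Ric=-g\) and arbitrarily small diameter.
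\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

A lower bound on the Ricci curvature passes to measured limits, whether or not the sequence collapses and whether or not its dimension stays bounded. Pasqualetto and Schultz \cite{PS} showed that these limits can be obtained as ultralimits, and characterised the sequences for which they exist. It is natural to ask what more is known about the limit when the spaces in the sequence satisfy the equation \(\Ric=Kg\), and not just the inequality \(\Ric\geq Kg\).

In this paper we answer the question for manifolds with convex boundary, and the answer is that nothing more is known. Every closed weighted \(n\)-manifold satisfying \(\CD(K,N)\), for an integer \(N\geq n+2\), is a limit of convex Einstein domains, with no loss in \(K\) or in \(N\). In this sense the curvature-dimension condition is the relaxation of the Einstein equation. We also prove a parabolic version of this statement, and a version for closed spaces of unbounded dimension.

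\section{General overview}

\subsection{Lower Ricci bounds and their limits}
The structure theory of \emph{Ricci limit spaces} goes back to Cheeger--Colding \cite{CC}. These spaces satisfy the condition \(\CD(K,N)\) of Lott--Villani \cite{LV} and Sturm \cite{St06}. Two features of this condition matter here. It is stable under limits, also when \(N=\infty\) \cite{GMS}, and it is inherited by convex subsets. In particular, its smooth models include the manifolds with convex boundary \cite{Han}.

Lott \cite{Lott03} used warped products with small spheres to realise weighted manifolds as collapsed limits of unweighted ones with a lower Ricci bound. Collapsed limits can also be very singular: their Hausdorff dimension need not be an integer \cite{PW}, and they need not have manifold points \cite{HNW}. For the collapse of thin manifolds with boundary under a lower Ricci bound, see \cite{HY}.

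\subsection{Upper Ricci bounds and the Einstein equation}
A non-collapsed limit of closed Einstein manifolds is a smooth Einstein manifold away from a small singular set \cite{CC}. Under collapse the equation can be lost. For example, Ricci-flat K3 surfaces can converge to a non-flat metric on \(S^2\) \cite{GW}. The limit metrics in such examples are still very special, and in dimension four they are subject to strong constraints \cite{Lott20}. Very recently, closed Einstein manifolds with \(\Ric=g\) that collapse to a point have been announced \cite{Kerr,Scale}.

On the synthetic side, Naber \cite{Naber} characterised two-sided Ricci bounds through dimension-free inequalities on path space. Sturm \cite{St21} proposed several notions of upper Ricci bound, one of which is stable provided that a certain modulus is uniform along the sequence. These works leave open how much of an upper bound can survive in a class that is closed under \emph{all} measured limits. We are not aware of a published result that determines the closure of a class of Einstein manifolds of arbitrary dimension.

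\subsection{About the method}
Our constructions rest on two classical tools. The first is the Cauchy problem for analytic Einstein metrics, solved by Koiso \cite{Koiso}; see also \cite{AMM}. Its use for embedding a given metric in an Einstein space goes back to Campbell and Magaard, and Moncrief \cite{Mon} constructed vacuum metrics from free analytic data on a Killing horizon. The second tool is Nash's embedding theorem \cite{Nash}, which we apply to the Ricci tensor and not to the metric. The plan is as follows.
\begin{itemize}
\item[1)] We embed an arbitrary closed analytic manifold totally geodesically in an Einstein manifold, in such a way that the excess \(\Ric-Kg\) is shared equally among the normal directions.
\item[2)] We show that thin tubes of variable radius around it are convex as soon as a Bakry--\'Emery tensor is larger than \(K\). This identifies the limits of convex Einstein domains.
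\item[3)] We carry out the same programme for the Ricci flow.
\item[4)] We remove the boundary, by sharing the excess among a large number of small closed fibres.
\end{itemize}
The fibres needed in 4) for a negative Einstein constant are constructed in the appendix.

\section{Statement of results}

All manifolds are connected and have positive dimension. A \textbf{convex Einstein domain} is a compact Riemannian manifold \((\Omega,G)\), with non-empty smooth boundary, such that \(\Ric_G\) is a constant multiple of \(G\) and the second fundamental form of \(\partial\Omega\) is positive definite. We equip it with its intrinsic distance and with a multiple of its volume measure.

\subsection{Limits of convex Einstein domains}
Our main result is Theorem \ref{thm:main}. Let \((M^n,g,e^{-f}\vol_g)\) be a closed weighted manifold, let \(K\in\R\), and let \(N\geq n+2\) be an integer. Then
\[
M\text{ is }\CD(K,N)\quad\Longleftrightarrow\quad
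\begin{array}{l}
M\text{ is a limit of }N\text{-dimensional convex Einstein domains}\\
\text{whose Einstein constants tend to }K.
\end{array}
\]
The constants can be taken equal to \(K\) if \(K\neq0\), or if the curvature bound on \(M\) is strict. For instance, every closed \(n\)-manifold of positive Ricci curvature is a limit of convex Ricci-flat domains of dimension \(n+2\).

The result extends to singular and unbounded spaces. Denote by \(\mathcal R(K,N)\) the class of \textbf{Ricci limits}, obtained from closed manifolds, and by \(\mathcal E(K,N)\) the class of \textbf{Einstein limits}, obtained from convex Einstein domains (Definition \ref{def:classes}). In Theorem \ref{thm:classes} we prove that
\[
\mathcal R(K,N)\subset\mathcal E(K,N+2)\subset\mathcal R(K,N+4),\qquad
\mathcal R(K,\infty)=\mathcal E(K,\infty).
\]
Thus every phenomenon that occurs for Ricci limits also occurs for Einstein limits, two dimensions higher.

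\subsection{Limits of Ricci flows}
By an \textbf{\(N\)-super Ricci flow} we mean a smooth family of weighted metrics with \(\frac12\partial_tg+\Ric_N\geq0\); compare \cite{MT,St18}. Theorem \ref{thm:flow} states that, for every integer \(N\geq n+1\), each such flow on a closed \(n\)-manifold is a limit of strictly convex, time-dependent domains in \(N\)-dimensional Ricci flows.

\subsection{Limits of closed spaces}
In Theorem \ref{thm:closed} we let the dimension diverge and use only spaces without boundary. Every space in \(\mathcal R(0,\infty)\) is a limit of closed manifolds with \(\sup|\Ric|\to0\). For \(K<0\), every space in \(\mathcal R(K,\infty)\) is a limit of closed manifolds with \(|\Ric|\leq|K|\), and also of closed orbifolds with \(\sup|\Ric-Kg|\to0\). Here and below, \(|\cdot|\) applied to a symmetric tensor is the operator norm.

It follows that no dimension-free condition that is stable under measured limits can distinguish a two-sided Ricci bound from a lower one (Corollary \ref{cor:nogo}). The statement about orbifolds relies on Theorem \ref{thm:small}, which provides K\"ahler--Einstein orbifolds with \(\Ric=-g\) whose diameter is doubly exponentially small in the dimension.

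\subsection{What is not proved}
The boundary is essential to our construction in bounded dimension, and the ambient Einstein manifolds and Ricci flows are incomplete. The closed spaces in Theorem \ref{thm:closed} are not exactly Einstein. We do not know whether the orbifolds can be replaced by manifolds when \(K<0\). Finally, we do not decide whether every \(\RCD(K,N)\) space is a Ricci limit; our results show that this is equivalent to asking whether it is an Einstein limit.

\part{Preliminaries}

\section{Terminology about weighted manifolds}

\subsection{The Bakry--\'Emery tensor}
A \emph{weighted manifold} \((M^n,g,f)\) is a Riemannian manifold equipped with the measure \(e^{-f}\vol_g\), where \(f\) is smooth. For \(N\in(n,\infty]\) we set
\[
\Ric_N\coloneqq\Ric_g+\Hess f-\frac{df\otimes df}{N-n}.
\]
If \(k\coloneqq N-n\) is finite and \(\rho\coloneqq e^{-f/k}\), then
\begin{equation}\label{eq:rho}
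\Ric_N=\Ric_g-k\,\frac{\Hess\rho}{\rho}.
\end{equation}
We use the following known facts.
\begin{itemize}
\item A closed weighted manifold is \(\CD(K,N)\) if and only if \(\Ric_N\geq Kg\) \cite{LV,St06}.
\item A compact \(N\)-manifold with convex boundary and \(\Ric\geq Kg\), with its intrinsic distance and its volume measure, is \(\CD(K,N)\) \cite{Han}.
\item If compact \(\CD(K_j,N)\) probability spaces converge to a compact space in the measured Gromov--Hausdorff sense and \(K_j\to K\), then the limit is \(\CD(K,N)\) \cite{LV,St06}.
\end{itemize}

\subsection{Warped products}
Let \((F,g_F)\) be an Einstein manifold or orbifold, of dimension \(d\) and with Einstein constant \(\kappa\). Given \(\varphi_1,\dots,\varphi_m\in C^\infty(M)\), consider the metric \(G=g+\sum_\alpha e^{2\varphi_\alpha}g_F\) on \(M\times F^m\), and put \(f\coloneqq-d\sum_\alpha\varphi_\alpha\). The warped product formulas \cite[9.106]{Besse}, applied one factor at a time, show that \(\Ric_G\) is block diagonal, with
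\begin{equation}\label{eq:warp}
\begin{split}
\Ric_G&=\Ric_g+\Hess f-d\sum_\alpha d\varphi_\alpha\otimes d\varphi_\alpha\quad\text{ on }TM,\\
\Ric_G&=\big(\kappa e^{-2\varphi_\alpha}-\Delta\varphi_\alpha+\langle\nabla f,\nabla\varphi_\alpha\rangle\big)G\quad\text{ on the }\alpha\text{-th copy of }TF.
\end{split}
\end{equation}
The projection onto \(M\) sends \(\vol_G\) to a constant multiple of \(e^{-f}\vol_g\).

\section{Measured convergence and ultralimits}

Compact spaces will carry probability measures, unless a multiple is specified. To prove that \(X_j\to X\) in the \emph{measured Gromov--Hausdorff} (mGH) sense, it is enough to find continuous surjections \(\pi_j\colon X_j\to X\) such that
\begin{equation}\label{eq:mGH}
\sup_{p,q\in X_j}\big|d_j(p,q)-d(\pi_jp,\pi_jq)\big|\to0,\qquad(\pi_j)_*\mm_j\rightharpoonup\mm.
\end{equation}

For general spaces we use the \emph{pointed measured Gromov} (pmG) convergence of \cite{GMS}. All spaces are then complete and separable, with boundedly finite measures of full support. This convergence is metrisable. It is implied by \eqref{eq:mGH} for any base points with \(\pi_j(p_j)=p\), also after multiplying all measures by one constant.

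By \cite{PS}, a pmG limit is isomorphic to the support of the ultralimit of the sequence. Conversely, if the ultralimit measure is concentrated on its support and the base point lies in the support, then the support is the pmG limit of a subsequence. So the following classes can be defined equally well by ultralimits.

\begin{definition}[Ricci limits and Einstein limits]\label{def:classes}
Let \(K\in\R\) and \(N\in\mathbb N\cup\{\infty\}\). Consider pmG limits of sequences \((X_j,d_{g_j},c_j\vol_{g_j},p_j)\), where \(c_j>0\) and \(\dim X_j\leq N\). Such a limit belongs to
\begin{itemize}
\item[\(\rm i)\)] \(\mathcal R(K,N)\), if the \(X_j\) are closed manifolds with \(\Ric\geq K_jg_j\) and \(K_j\to K\);
\item[\(\rm ii)\)] \(\mathcal E(K,N)\), if the \(X_j\) are convex Einstein domains with \(\Ric=K_jg_j\) and \(K_j\to K\).
\end{itemize}
\end{definition}

\section{Analytic Cauchy problems}

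Every closed smooth manifold has a compatible real analytic structure, for which analytic tensor fields are \(C^\infty\)-dense among smooth ones \cite{Grauert}. The same holds for tensor fields depending on a parameter in a compact interval.

We apply the Cauchy--Kovalevskaya theorem to analytic second order systems that can be solved for the second derivative transversal to a hypersurface. By uniqueness, the local analytic solutions fit together near any compact part of the hypersurface. For the same reason, the solution inherits every symmetry of the equation and of the data. For Einstein metrics we use the following special case of Koiso's theorem.

\begin{theorem}[{\cite{Koiso}, \cite[Theorem 2.1]{AMM}}]\label{thm:Koiso}
Let \((\Sigma^d,h)\) be an analytic Riemannian manifold with \(\Scal_h\equiv(d-1)K\). Then there is a unique germ along \(\Sigma\times\{0\}\) of an analytic metric \(G=ds^2+h_s\) on \(\Sigma\times\R\) such that \(\Ric_G=KG\), \(h_0=h\) and \(\partial_sh_s|_{s=0}=0\).
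\end{theorem}

The tangential part of the Einstein equation at \(s=0\) then reads
\begin{equation}\label{eq:second}
\partial_s^2h_s|_{s=0}=2(\Ric_h-Kh).
\end{equation}

\part{Limits of convex Einstein domains}

Throughout this chapter \((M^n,g)\) is closed, and we identify it with \(M\times\{0\}\subset M\times\R^k\). Points of \(M\times\R^k\) are written \((x,y)\). The indices \(i,j,l\) refer to \(M\) and the indices \(a,b,c\) to \(\R^k\). A smooth tensor is \(O(|y|^m)\) if it vanishes to order \(m\) along \(M\); such a relation can be differentiated.

\section{Convex tubes}

\begin{definition}[Thickening]\label{def:thick}
Let \(A\) be a symmetric \(2\)-tensor on \(M\). An \emph{\(A\)-thickening} of \(g\) of codimension \(k\) is a smooth metric, defined near \(M\) in \(M\times\R^k\), of the form
\[
G=g+|y|^2A+|dy|^2+\sum_{a,b}\beta_{ab}\,dy^ady^b+O(|y|^3),\qquad\beta_{ab}=O(|y|^2).
\]
\end{definition}

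We need the curvature along \(M\) of slightly more general metrics. Suppose that \(G=g+|dy|^2+Q\) with \(Q=O(|y|^2)\). Then \(M\) is totally geodesic. At points of \(M\) the first derivatives of \(Q\) vanish, and so do all its second derivatives that involve a direction tangent to \(M\). Hence, for \(X\in TM\) and \(a\neq b\), the coordinate formula for the curvature tensor gives
\begin{equation}\label{eq:curv}
\begin{split}
R(X,\partial_a,\partial_a,X)&=-\tfrac12\partial_a^2Q(X,X),\\
R(\partial_a,\partial_b,\partial_b,\partial_a)&=\partial_a\partial_bQ_{ab}-\tfrac12\partial_a^2Q_{bb}-\tfrac12\partial_b^2Q_{aa}.
\end{split}
\end{equation}
In particular, along \(M\),
\begin{equation}\label{eq:ric}
\Ric_G(X,X)=\Ric_g(X,X)-\tfrac12\sum_a\partial_a^2Q(X,X).
\end{equation}

For constant \(\rho\), the convexity statement in the next lemma is the familiar convexity of tubes around a totally geodesic submanifold with negative mixed sectional curvatures; compare \cite{TW}.

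\begin{lemma}[Tubes of variable radius]\label{lem:tube}
Let \(G\) be an \(A\)-thickening of \(g\) of codimension \(k\geq1\). Let \(\rho\) be a smooth positive function on \(M\) such that
\begin{equation}\label{eq:tubehyp}
A-\frac{\Hess_g\rho}{\rho}>0.
\end{equation}
Then, for all small \(\delta>0\), the domain \(\Omega_\delta\coloneqq\{|y|\leq\delta\rho(x)\}\) has strictly convex boundary with respect to \(G\). As \(\delta\to0\), it converges in the mGH sense to \((M,g)\) with the normalised measure \(\rho^k\vol_g\). If the data depend smoothly on a parameter in a compact interval, both statements are uniform in the parameter.
\end{lemma}

\begin{proof}
\step{1} By Definition \ref{def:thick}, the mixed entries \(G_{ia}\) and \(G^{ia}\) are \(O(|y|^3)\). Therefore the Christoffel symbols of \(G\) satisfy
\[
\begin{array}{lll}
\Gamma^a_{ij}=-y^aA_{ij}+O(|y|^2),\quad&\Gamma^a_{ib}=O(|y|^2),\quad&\Gamma^a_{bc}=O(|y|),\\[2pt]
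\Gamma^l_{ij}=\Gamma^l_{ij}(g)+O(|y|^2),&\Gamma^l_{ia}=O(|y|),&\Gamma^l_{ab}=O(|y|^2).
\end{array}
\]
Put \(F\coloneqq\frac12(|y|^2-\delta^2\rho^2)\), so that \(\Omega_\delta=\{F\leq0\}\). On \(\partial\Omega_\delta\) we have \(|y|=\delta\rho\) and \(dF\neq0\). For a vector \(V=(X,Y)\) at a boundary point we obtain
\begin{equation}\label{eq:hessF}
\begin{split}
\Hess_GF(V,V)={}&|Y|^2-\delta^2d\rho(X)^2+\delta^2\big(\rho^2A-\rho\Hess_g\rho\big)(X,X)\\
&+O\big(\delta^3|X|^2+\delta^2|Y|^2\big).
\end{split}
\end{equation}
Here the mixed errors, of size \(\delta^3|X||Y|\), have been absorbed in the other two.

\step{2} Let \(V\) be tangent to \(\partial\Omega_\delta\), that is, \(y\cdot Y=\delta^2\rho\,d\rho(X)\). Then the component of \(Y\) along \(y/|y|\) is \(\delta\,d\rho(X)\). If \(Y^\perp\) is the component orthogonal to \(y\), we get \(|Y|^2=|Y^\perp|^2+\delta^2d\rho(X)^2\), and \eqref{eq:hessF} becomes
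\[
\Hess_GF(V,V)=|Y^\perp|^2+\delta^2\rho^2\Big(A-\frac{\Hess_g\rho}{\rho}\Big)(X,X)+O(\delta)\big(|Y^\perp|^2+\delta^2|X|^2\big).
\]
A tangent vector with \(X=0\) and \(Y^\perp=0\) vanishes. So by \eqref{eq:tubehyp} and compactness, \(\Hess_GF\) is positive definite on \(T\partial\Omega_\delta\) for small \(\delta\). The second fundamental form of \(\partial\Omega_\delta\) is \(\Hess_GF/|\nabla F|\), so the boundary is strictly convex.

\step{3} On \(\Omega_\delta\), the metric \(G\) lies between \((1-C\delta^2)(g+|dy|^2)\) and \((1+C\delta^2)(g+|dy|^2)\). Let \(\pi\colon\Omega_\delta\to M\) be the projection. Projecting curves gives
\[
d_{\Omega_\delta}(p,q)\geq(1-C\delta^2)\,d_g(\pi p,\pi q).
\]
Joining \(p\) and \(q\) radially to \(M\) gives \(d_{\Omega_\delta}(p,q)\leq d_g(\pi p,\pi q)+C\delta\). Finally,
\[
\pi_*\vol_G=\big(1+O(\delta^2)\big)\,\omega_k\delta^k\rho^k\vol_g,
\]
where \(\omega_k\) is the volume of the unit ball of \(\R^k\). This proves \eqref{eq:mGH}. All constants depend only on finitely many derivatives of the data and on lower bounds for \(g\), for \(\rho\) and for the tensor in \eqref{eq:tubehyp}, which gives the uniformity.
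\end{proof}

\section{Construction of the Einstein thickening}

By \eqref{eq:ric}, an \(A\)-thickening of codimension \(k\) can satisfy \(\Ric_G=KG\) only if \(kA=\Ric_g-Kg\). For \(k=1\), the Gauss equation also forces \(\Scal_g\) to be constant. We now show that for \(k\geq2\) there is no condition on \(g\).

\begin{proposition}[Einstein thickening]\label{prop:thick}
Let \((M^n,g)\) be a closed analytic Riemannian manifold, let \(K\in\R\), and let \(k\geq2\). Set
\[
A\coloneqq\frac{\Ric_g-Kg}{k}.
\]
Then \(g\) has an \(A\)-thickening \(G\) of codimension \(k\) with \(\Ric_G=KG\).
\end{proposition}

\begin{proof}
Put \(\ell\coloneqq k-1\geq1\) and \(d\coloneqq n+\ell\geq2\), and write \(y=(z,s)\in\R^\ell\times\R\). We first construct the metric on \(\{s=0\}\), and then extend it.

\step{1} Near \(M\) in \(M\times\R^\ell\), consider the analytic metric
\[
\bar h\coloneqq g+|z|^2A+(1+c|z|^2)|dz|^2,\qquad c\coloneqq-\frac{K+\tr A}{2\ell}.
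\]
It is invariant under each reflection \(z^a\mapsto-z^a\). By \eqref{eq:curv}, along \(M\) we have \(R(X,\partial_a,\partial_a,X)=-A(X,X)\), and \(R(\partial_a,\partial_b,\partial_b,\partial_a)=-2c\) for \(a\neq b\). Since \(\Scal_g=nK+(\ell+1)\tr A\), it follows that along \(M\)
\begin{equation}\label{eq:scal}
\begin{split}
\Scal_{\bar h}&=\Scal_g-2\ell\tr A-2c\,\ell(\ell-1)\\
&=nK-(\ell-1)\tr A+(\ell-1)(K+\tr A)=(d-1)K.
\end{split}
\end{equation}

\step{2} We make this identity hold near \(M\) without changing the \(3\)-jet of \(\bar h\) along \(M\). The metric \(h\coloneqq e^{2u}\bar h\) has scalar curvature \((d-1)K\) if and only if
\begin{equation}\label{eq:conf}
2(d-1)\Delta_{\bar h}u+(d-1)(d-2)|du|_{\bar h}^2=\Scal_{\bar h}-(d-1)Ke^{2u}.
\end{equation}
By the Cauchy--Kovalevskaya theorem, this equation has an analytic solution near \(M\) with \(u=\partial u/\partial z^1=0\) on \(\{z^1=0\}\). The solution is even in each \(z^a\). Thus \(u=(z^1)^2w\), with \(w\) analytic and even in each \(z^a\).

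Along \(M\) we have \(u=0\), \(du=0\) and \(\Delta_{\bar h}u=2w\). So \eqref{eq:scal} and \eqref{eq:conf} give \(w=0\) on \(M\). By evenness \(w=O(|z|^2)\), and hence
\[
h=\bar h+O(|z|^4),\qquad\Scal_h\equiv(d-1)K.
\]

\step{3} Theorem \ref{thm:Koiso} now gives an analytic metric \(G=ds^2+h_s\) near \(M\) in \(M\times\R^k\), with \(\Ric_G=KG\). By uniqueness, it is invariant under the reflection of each coordinate of \(y\). By \eqref{eq:second} and the evenness in \(s\),
\[
G=ds^2+h+s^2B+O(s^4),\qquad B\coloneqq\Ric_h-Kh.
\]
We examine the three blocks of \(B\). By \eqref{eq:ric}, along \(M\) its restriction to \(TM\) is
\[
\Ric_g-\ell A-Kg=A.
\]
The entries \(B_{ij}\) are even in \(z\), so \(G_{ij}=g_{ij}+(|z|^2+s^2)A_{ij}+O(|y|^4)\). The entries \(B_{ia}\) are odd in \(z^a\), so the mixed entries of \(G\) are \(O(|y|^3)\). The remaining block of \(G\) is \(|dy|^2+O(|y|^2)\). Thus \(G\) is an \(A\)-thickening.
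\end{proof}

\begin{theorem}[\(\CD(K,N)\) as the relaxation of the Einstein equation]\label{thm:main}
Let \((M^n,g,f)\) be a closed weighted manifold, let \(K\in\R\), and let \(N\geq n+2\) be an integer. Then the following conditions are equivalent:
\begin{itemize}
\item[\(\rm i)\)] \((M,g,f)\) satisfies \(\CD(K,N)\), that is, \(\Ric_N\geq Kg\).
\item[\(\rm ii)\)] \((M,g,f)\) is the mGH limit of a sequence of \(N\)-dimensional convex Einstein domains, with Einstein constants \(K_j\to K\).
\end{itemize}
The domains can be chosen diffeomorphic to the product of \(M\) with a closed \((N-n)\)-ball. If \(K\neq0\), or if \(\Ric_N>Kg\), then one can take \(K_j=K\) for all \(j\).
\end{theorem}

\begin{proof}
\({\rm ii)}\Longrightarrow{\rm i)}\). The domains are \(\CD(K_j,N)\), and this condition is stable.

\({\rm i)}\Longrightarrow{\rm ii)}\). Suppose first that \(\Ric_N>Kg\). This condition is open under \(C^2\)-small changes of \(g\), and such changes move the space little in the mGH sense. So, by a diagonal argument, we may assume that \(g\) is analytic.

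Put \(k\coloneqq N-n\) and \(\rho\coloneqq e^{-f/k}\), and let \(G\) be the thickening of Proposition \ref{prop:thick}. By \eqref{eq:rho},
\[
A-\frac{\Hess_g\rho}{\rho}=\frac{\Ric_N-Kg}{k}>0.
\]
Lemma \ref{lem:tube} shows that the \((\Omega_\delta,G)\) are convex Einstein domains with constant \(K\). They converge to \((M,g)\) with the normalised measure \(\rho^k\vol_g=e^{-f}\vol_g\).

In general, apply this with \(K_j\coloneqq K-1/j\) in place of \(K\), and take a diagonal sequence. If \(K\neq0\), multiply the \(j\)-th metric by \(K_j/K\), which is positive for large \(j\) and tends to \(1\). The Einstein constant becomes \(K\) and the limit does not change.
\end{proof}

\section{Relation with Ricci limit spaces}

To compare the two classes in Definition \ref{def:classes}, we also have to approximate convex domains by closed manifolds. We use the usual device of passing to the boundary of a thin convex body.

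\begin{lemma}\label{lem:close}
Let \((\Omega^N,g)\) be a compact manifold with non-empty, strictly convex boundary and \(\Ric_g\geq Kg\). Then \(\Omega\) is an mGH limit of closed \((N+2)\)-manifolds whose Ricci curvature is at least \(K-o(1)\).
\end{lemma}

\begin{proof}
\step{1} Let \(t\) be the distance from \(\partial\Omega\). Fix a smooth, concave, non-decreasing function \(\chi\) on \([0,\infty)\) with \(\chi(0)=0\), \(\chi'(0)>0\), \(\chi''(0)<0\), and \(\chi=1\) on \([1,\infty)\). For small \(\tau>0\), the function \(u\coloneqq\chi(t/\tau)\) is smooth and \(\Hess u\leq0\). Moreover, \(\Hess u\leq-cg\) on a neighbourhood \(U\) of \(\partial\Omega\), for some \(c>0\). We keep \(\tau\) fixed and consider
\[
X_\eps\coloneqq\big\{(x,y)\in\Omega\times\R^3\;:\;|y|^2=\eps^2u(x)\big\}.
\]
This is a smooth closed hypersurface, because \(du\neq0\) on \(\partial\Omega\). Put \(D\coloneqq\eps(4u+\eps^2|\nabla u|^2)^{1/2}\). The unit normal and the second fundamental form are
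\[
\nu=\frac{(-\eps^2\nabla u,\,2y)}{D},\qquad\mathrm{II}=\frac{2|dy|^2-\eps^2\Hess u}{D}\geq0.
\]

\step{2} By continuity, it is enough to estimate the Ricci curvature where \(y\neq0\). By the \(O(3)\) symmetry, both \(\mathrm{II}\) and \(\Ric_{X_\eps}\) preserve the tangent plane of the sphere \(\{x\}\times\{|y|=\text{const}\}\) and its orthogonal complement. The two principal curvatures along the sphere are \(2/D\). If \(H\) is the trace of \(\mathrm{II}\), the Gauss equation reads
\[
\Ric_{X_\eps}(V,V)=\Ric_{\Omega\times\R^3}(V,V)-R(V,\nu,\nu,V)+(H\,\mathrm{II}-\mathrm{II}^2)(V,V).
\]
Along the sphere this is at least \(4D^{-2}|V|^2\), and \(4D^{-2}\geq K\) for small \(\eps\).

On the orthogonal complement we have \(H\,\mathrm{II}-\mathrm{II}^2\geq(4/D)\,\mathrm{II}\). So for \(V=(X,Y)\) in the complement,
\[
\Ric_{X_\eps}(V,V)\geq K|X|^2+\frac{8}{D^2}|Y|^2+\frac{\eps^2}{D^2}\Big(-4\Hess u(X,X)-C\eps^2|X|^2\Big),
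\]
where \(C\) does not depend on \(\eps\). On \(U\), the last bracket is non-negative for small \(\eps\). Outside \(U\), the factor \(\eps^2/D^2\leq1/(4u)\) is bounded. Hence the Ricci curvature of \(X_\eps\) is at least \(K-O(\eps^2)\).

\step{3} The projection \(X_\eps\to\Omega\) is \(1\)-Lipschitz, and its fibres have diameter \(O(\eps)\). Fix a small \(\sigma>0\). Curves in \(\{t\geq\sigma\}\) lift to \(X_\eps\) with length multiplied by \(1+o(1)\) as \(\eps\to0\). Every point of \(X_\eps\) is within \(\sigma+O(\eps)\) of the preimage of \(\{t\geq\sigma\}\). As \(\sigma\to0\), the intrinsic distance of \(\{t\geq\sigma\}\) tends uniformly to that of \(\Omega\). So the first condition in \eqref{eq:mGH} holds.

The volume of \(X_\eps\) projects to \(4\pi\eps^2\big(u^2+\eps^2u|\nabla u|^2/4\big)^{1/2}\vol_g\). Thus \(X_\eps\) converges to \(\Omega\) with the normalised measure \(u\vol_g\). Letting \(\tau\to0\) and taking a diagonal sequence completes the proof.
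\end{proof}

\begin{theorem}[Einstein limits and Ricci limits]\label{thm:classes}
For every \(K\in\R\) and \(N\in\mathbb N\),
\[
\mathcal R(K,N)\subset\mathcal E(K,N+2)\subset\mathcal R(K,N+4).
\]
Moreover, \(\mathcal R(K,\infty)=\mathcal E(K,\infty)\).
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} with \(f=0\), a closed \(n\)-manifold with \(\Ric\geq K_jg\) is an mGH limit of convex Einstein domains of dimension \(n+2\), with constants tending to \(K_j\). By Lemma \ref{lem:close}, a convex Einstein domain with constant \(K_j\) is an mGH limit of closed manifolds with two more dimensions and Ricci curvature at least \(K_j-o(1)\). Since pmG convergence is metrisable, all inclusions follow by taking diagonal sequences.
\end{proof}

\section{Super Ricci flows as limits of Ricci flows}

For the Ricci flow there is no scalar constraint, and one extra dimension is enough.

\begin{theorem}\label{thm:flow}
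Let \(M^n\) be closed and let \(N\geq n+1\) be an integer. Let \((g_t,f_t)\), \(t\in[0,T]\), be a smooth family with
\begin{equation}\label{eq:super}
\tfrac12\partial_tg_t+\Ric_N(g_t,f_t)\geq0.
\end{equation}
Then there are open \(N\)-manifolds \(U_j\supset M\), solutions \((G_{j,t})_{t\in[0,T]}\) of \(\partial_tG=-2\Ric_G\) on \(U_j\), and compact domains \(M\subset\Omega_{j,t}\subset U_j\) depending smoothly on \(t\), such that:
\begin{itemize}
\item[\(\rm i)\)] \(M\) is totally geodesic for \(G_{j,t}\), and the induced metrics converge to \(g_t\) smoothly on \(M\times[0,T]\);
\item[\(\rm ii)\)] \(\partial\Omega_{j,t}\) is strictly convex for \(G_{j,t}\);
\item[\(\rm iii)\)] \((\Omega_{j,t},G_{j,t})\to(M,g_t,f_t)\) in the mGH sense, uniformly in \(t\), through maps that restrict to the identity on \(M\).
\end{itemize}
\end{theorem}

\begin{proof}
\step{1} For \(\eps>0\) put \(\sigma(t)\coloneqq\eps^{-1}\log(1+\eps t)\leq t\), and replace \((g_t,f_t)\) by \(\big((1+\eps t)g_{\sigma(t)},f_{\sigma(t)}\big)\). The tensor \(\Ric_N\) is invariant under constant rescalings of the metric. So the left-hand side of \eqref{eq:super} becomes its old value at time \(\sigma(t)\), plus \(\frac\eps2g_{\sigma(t)}\). By approximation, we may therefore assume that \eqref{eq:super} is strict, and then that \(g_t\) is analytic in \((x,t)\) near \(M\times[0,T]\). Set
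\[
k\coloneqq N-n,\qquad A_t\coloneqq\frac{\Ric_{g_t}+\frac12\partial_tg_t}{k},\qquad\rho_t\coloneqq e^{-f_t/k}.
\]
By \eqref{eq:rho}, condition \eqref{eq:tubehyp} holds for every \(t\).

\step{2} Write \(y=(z,s)\in\R^{k-1}\times\R\), and let \(\hat\Gamma\) be the Christoffel symbols of \(g_t+|dy|^2\). Consider the Ricci--DeTurck equation \cite{DeT}
\begin{equation}\label{eq:DeT}
\partial_tG=-2\Ric_G+\mathcal L_WG,\qquad W^\gamma\coloneqq G^{\alpha\beta}\big(\Gamma^\gamma_{\alpha\beta}-\hat\Gamma^\gamma_{\alpha\beta}\big).
\end{equation}
Its right-hand side is \(G^{\alpha\beta}\partial_\alpha\partial_\beta G\) plus analytic terms of lower order, so the equation can be solved for \(\partial_s^2G\). We treat \(t\) as a tangential variable and prescribe
\[
G=g_t+|z|^2A_t+|dy|^2,\qquad\partial_sG=0\qquad\text{ on }\{s=0\}.
\]
The Cauchy--Kovalevskaya theorem gives a solution near \(M\times[0,T]\). It is invariant under the reflection of each coordinate of \(y\).

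\step{3} The solution differs from its Cauchy datum by \(O(s^2)\). Its mixed entries are odd in \(y\), so they are \(O(|y|^3)\). Its entries along \(TM\) are even, so they have the form
\[
g_t+|z|^2A_t+s^2B_t+O(|y|^4)
\]
for some tensor \(B_t\) on \(M\). Since \(G-g_t-|dy|^2=O(|y|^2)\), the field \(W\) vanishes on \(M\). Hence \(\mathcal L_WG\) vanishes on \(TM\) along \(M\). Restricting \eqref{eq:DeT} to \(TM\) and using \eqref{eq:ric}, we find
\[
\partial_tg_t=-2\big(\Ric_{g_t}-(k-1)A_t-B_t\big),
\]
that is, \(B_t=A_t\). So \(G_t\) is an \(A_t\)-thickening of \(g_t\), and Lemma \ref{lem:tube} applies to the domains \(\{|y|\leq\delta\rho_t\}\), uniformly in \(t\).

\step{4} Let \(\Psi_t\) be the flow of \(-W\). It fixes \(M\) pointwise, so it is defined on a neighbourhood \(U\) of \(M\) for all \(t\in[0,T]\). The metrics \(\Psi_t^*G_t\) solve the Ricci flow on \(U\). For small \(\delta\), the sets \(\Psi_t^{-1}\{|y|\leq\delta\rho_t\}\) are compact subsets of \(U\), isometric to the domains of \textsc{Step 3}. Letting \(\delta\to0\) proves the theorem.
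\end{proof}

\part{Limits of closed almost Einstein spaces}

\section{Transfer of the Ricci excess to the fibres}

In the previous chapter, the excess \(\Ric_N-Kg\) was carried by the second fundamental form of the boundary. Here it is absorbed by the term \(d\sum_\alpha d\varphi_\alpha\otimes d\varphi_\alpha\) in \eqref{eq:warp}. This term is quadratic in the warping functions, while the error they cause on the fibres is linear and has no factor \(d\). Warping functions of size \(d^{-1/2}\) therefore change the curvature of the base by a definite amount, and barely affect that of the fibres. The weight is produced as in \cite{Lott03}.

\begin{proposition}\label{prop:transfer}
Let \(\kappa\in\R\), and suppose that there are closed connected Einstein orbifolds with constant \(\kappa\), positive dimension and arbitrarily small diameter. Let \((M,g,f)\) be a closed weighted manifold with \(\Ric_\infty\geq Kg\). Then \((M,g,f)\) is the mGH limit of closed orbifolds \((M\times Y_j,G_j)\) such that \(G_j\) and \(\Ric_{G_j}\) are block diagonal, and
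\[
\Ric_{G_j}-KG_j\to0\ \text{ on }TM,\qquad\Ric_{G_j}-\kappa G_j\to0\ \text{ on }TY_j,
\]
uniformly in the operator norm. Each \(Y_j\) is a product of the given orbifolds.
\end{proposition}

\begin{proof}
Fix \(\eps>0\). The tensor \(S\coloneqq\Ric_\infty-(K-\eps)g\) is a Riemannian metric on \(M\). By Nash's theorem \cite{Nash}, there are \(\Phi_1,\dots,\Phi_q\in C^\infty(M)\) with
\[
S=\sum_{m=1}^qd\Phi_m\otimes d\Phi_m.
\]
A product of \(L\) copies of an orbifold of diameter at most \(1/L\) has diameter at most \(L^{-1/2}\). So we can choose an Einstein orbifold \(F\) with constant \(\kappa\), whose dimension \(d\) is as large and whose diameter is as small as we wish. On \(M\times F^{2q}\), consider the warped metric \(G\) with the \(2q\) warping functions
\[
\varphi_{m,\pm}\coloneqq\pm\frac{\Phi_m}{\sqrt{2d}}-\frac{f}{2qd}.
\]
They satisfy
\[
-d\sum_{m,\pm}\varphi_{m,\pm}=f,\qquad d\sum_{m,\pm}d\varphi_{m,\pm}\otimes d\varphi_{m,\pm}=S+\frac{df\otimes df}{2qd}.
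\]
By \eqref{eq:warp}, the Ricci tensor of \(G\) on \(TM\) is
\[
(K-\eps)g-\frac{df\otimes df}{2qd}.
\]
Since \(\|\varphi_{m,\pm}\|_{C^2}\leq Cd^{-1/2}\), on each copy of \(TF\) it is \(\big(\kappa+O(d^{-1/2})\big)G\). The constants do not depend on \(F\).

The projection onto \(M\) is \(1\)-Lipschitz, and curves in \(M\) lift with the same length. Its fibres have diameter at most \(C\diam F\), and it sends \(\vol_G\) to a multiple of \(e^{-f}\vol_g\). Hence we can choose \(F\) so that all the errors in the statement and in \eqref{eq:mGH} are at most \(2\eps\).
\end{proof}

\section{The closure of two-sided Ricci bounds}

\begin{theorem}\label{thm:closed}
Let \(K\leq0\). Let \(X\) be a space in \(\mathcal R(K,\infty)\), or a closed weighted manifold with \(\Ric_\infty\geq Kg\).
\begin{itemize}
\item[\(\rm i)\)] If \(K=0\), then \(X\) is a pmG limit of closed manifolds with \(\sup|\Ric|\to0\).
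\item[\(\rm ii)\)] If \(K<0\), then \(X\) is a pmG limit of closed manifolds with \(Kg_j\leq\Ric\leq\eps_jg_j\), where \(\eps_j\to0\).
\item[\(\rm iii)\)] If \(K<0\), then \(X\) is a pmG limit of closed orbifolds with \(\sup|\Ric-Kg_j|\to0\).
\end{itemize}
The approximating spaces carry multiples of their volume measures. If \(X\) is a closed weighted manifold, the convergence holds in the mGH sense.
\end{theorem}

\begin{proof}
By a diagonal argument, it is enough to treat a closed weighted manifold with \(\Ric_\infty\geq K'g\), allowing curvature errors that tend to zero as \(K'\to K\). Apply Proposition \ref{prop:transfer} with \(K'\) in place of \(K\).

For i) and ii) we take \(\kappa=0\) and use short circles, so that the \(Y_j\) are tori. This gives i). For \(K<0\) it gives Ricci eigenvalues in \([K-o(1),o(1)]\), and multiplying the metrics by suitable factors tending to \(1\) gives ii). For iii) we take \(\kappa=K\) and use the orbifolds of Theorem \ref{thm:small}, with their metrics divided by \(|K|\).
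\end{proof}

\begin{remark}
Proposition \ref{prop:transfer} does not require \(K\leq0\). For \(\kappa=K>0\), its hypothesis is supplied by the manifolds announced in \cite{Kerr,Scale}. We do not rely on those results.
\end{remark}

\begin{corollary}\label{cor:nogo}
Let \(\mathcal C\) be a class of pointed metric measure spaces that is closed under pmG convergence. In the following statements, all base points and all normalisations of the measures are allowed.
\begin{itemize}
\item[\(\rm i)\)] Let \(\Lambda>0\). If \(\mathcal C\) contains all closed manifolds with \(|\Ric|\leq\Lambda\), then it contains \(\mathcal R(-\Lambda,\infty)\) and all closed weighted manifolds with \(\Ric_\infty\geq-\Lambda g\).
\item[\(\rm ii)\)] If \(\mathcal C\) contains all \(N\)-dimensional convex Einstein domains with constant \(K\), then it contains all closed weighted manifolds of dimension at most \(N-2\) with \(\Ric_N>Kg\).
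\end{itemize}
\end{corollary}

\begin{proof}
Item i) follows from Theorem \ref{thm:closed} ii), and item ii) from Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Negative K\"ahler--Einstein orbifolds of small diameter}

Let \(a_0\coloneqq2\) and \(a_{i+1}\coloneqq a_i^2-a_i+1\) be Sylvester's sequence. Fix \(n\geq1\) and put \(a\coloneqq a_{n+1}\). By induction,
\begin{equation}\label{eq:syl}
\delta\coloneqq1-\sum_{i=0}^{n+1}\frac1{a_i}=\frac1{a(a-1)},\qquad a-1\geq2^{2^n}.
\end{equation}
Let \(P_n\) be the hyperplane \(\{x_0+\dots+x_{n+1}=0\}\subset\C\mathbb P^{n+1}\), with the orbifold structure that has ramification index \(a_i\) along \(H_i\coloneqq\{x_i=0\}\). This is Koll\'ar's example of a pair of small volume \cite{Kollar}; orbifolds of this type with positive first Chern class are studied in \cite{GK}.

The orbifold canonical class of \(P_n\) is \(\delta\) times the hyperplane class, so it is ample. By the orbifold version of the Aubin--Yau theorem \cite{Faulk}, \(P_n\) has a K\"ahler metric \(g\), with K\"ahler form \(\omega\), such that \(\Ric_g=-g\).

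\begin{theorem}\label{thm:small}
There is an absolute constant \(C\) such that, for all large \(n\),
\[
\diam(P_n,g)\leq C\,n^9\,2^{-2^{n-1}}.
\]
\end{theorem}

The proof bounds average distances by the areas of holomorphic curves, and then applies volume comparison. In fixed dimension this scheme is known from \cite{DPS,Tos}. Here we have to follow the dependence on \(n\) and on the cone angles.

\begin{proof}
\step{1} We describe the volume measure. Let \(\omega_0\coloneqq i\partial\bar\partial\log|x|^2\), so that lines have \(\omega_0\)-area \(2\pi\). For \(j\neq k\), consider the chart where \(x_j=1\), with coordinates \((x_i)_{i\neq j,k}\) and Lebesgue measure \(\mathcal L\). In this chart set
\[
\mu\coloneqq|x|^{2\delta}\prod_{i=0}^{n+1}|x_i|^{2/a_i-2}\,\mathcal L.
\]
We have \(\omega_0^n=c_n|x|^{-2(n+1)}\mathcal L\), and by symmetry \(c_n\) does not depend on \((j,k)\). So \(\mu=c_n^{-1}\prod_i(|x_i|/|x|)^{2/a_i-2}\,\omega_0^n\) is globally defined.

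In the orbifold charts, where \(x_i=w_i^{a_i}\) for the vanishing coordinates, \(\mu\) is a smooth positive volume form. Thus the normalised volume measure \(\mm\) of \(g\) can be written as
\[
\mm=Z^{-1}e^{\delta\psi}\mu,\qquad\psi\in C(P_n),\quad\max\psi=0,\quad Z\leq\mu(P_n).
\]
Away from the \(H_i\), the equation \(\Ric_g=-g\) says that \(\omega=\delta(\omega_0+i\partial\bar\partial\psi)\). Being continuous, \(\psi\) is therefore \(\omega_0\)-plurisubharmonic on all of \(P_n\).

\step{2} We compare \(\mm\) with a product measure. The space \(P_n\) is covered by the sets where \(|x_j|\geq|x_k|\geq|x_i|\) for all \(i\neq j,k\). On such a set normalise \(x_j=1\). Then the coordinates lie in the unit polydisc, \(|x|^2\leq n+2\), and \(|x_k|\geq1/(n+1)\) because \(\sum_ix_i=0\). Now
\[
\int_{|\zeta|<r}|\zeta|^{2/a_i-2}\,d\mathcal L(\zeta)=\pi a_i\,r^{2/a_i},
\]
and \(a_0,a_1\) are the two smallest indices. Summing over \((j,k)\), we obtain
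\[
\mu(P_n)\leq(n+2)^5\pi^n\prod_{i\geq2}a_i.
\]

From now on we use the chart \(x_0=1\), with coordinates \(x'=(x_2,\dots,x_{n+1})\). Put \(r\coloneqq1/(2n)\). Let \(\nu\) be the law of the point with coordinates \(x_i=rz_i^{a_i}\), where \(z_2,\dots,z_{n+1}\) are independent and uniformly distributed in the unit disc. The density of \(\nu\) on the polydisc of radius \(r\) is proportional to \(\prod_{i\geq2}|x_i|^{2/a_i-2}\).

On this polydisc, \(\frac12\leq|x_1|\leq\frac32\) and \(1\leq|x|^2\leq4\). Moreover \(\prod_{i\geq2}r^{2/a_i}\geq r^2\). Hence \(\mu\geq\frac49r^2\pi^n\big(\prod_{i\geq2}a_i\big)\nu\), and so
\begin{equation}\label{eq:mnu}
\mm\geq\frac{e^{\delta\psi}}{9n^2(n+2)^5}\,\nu.
\end{equation}

\step{3} We claim that, for large \(n\),
\begin{equation}\label{eq:psi}
\nu\big(\{\delta\psi<-1\}\big)\leq\tfrac14.
\end{equation}
The function \(u\coloneqq\psi+\log|x|^2\) is continuous and plurisubharmonic on \(\C^n\), and \(u\leq\log|x|^2\). Let \(m_0\) be its maximum on the closed unit polydisc. The maximum principle on complex lines through the origin gives
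\[
u\leq m_0+\log^+\|x'\|_\infty^2\leq m_0+\log|x|^2.
\]
Since \(\max\psi=0\), this shows that \(m_0\geq0\).

On the polydisc of radius \(2\), the function \(m_0+\log4-u\) is non-negative and plurisuperharmonic. It takes the value \(\log4\) at a point of the closed unit polydisc. At that point, each factor of the Poisson kernel of the larger polydisc is at least \(1/3\). Hence the mean of this function over the torus \(\{|x_i|=2,\ i\geq2\}\) is at most \(3^n\log4\), and the mean of \(u\) over that torus is at least \(-3^n\log4\).

The mean of \(u\) over the torus \(\{\log|x_i|^2=t_i\}\) is convex in each \(t_i\). By the growth of \(u\), its slope in each \(t_i\) is at most \(1\). Since \(\nu\) is a mixture of uniform measures on such tori,
\[
\int u\,d\nu\geq-3^n\log4-\sum_{i\geq2}\int\log\frac4{|x_i|^2}\,d\nu=-3^n\log4-\sum_{i\geq2}\big(\log(16n^2)+a_i\big).
\]
Therefore
\[
0\leq\int(-\delta\psi)\,d\nu\leq\delta\big((3^n+1)\log4+n\log(16n^2)+na\big).
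\]
By \eqref{eq:syl} this tends to \(0\), and Markov's inequality gives \eqref{eq:psi}.

\step{4} We claim that
\begin{equation}\label{eq:avg}
\iint d_g(p,q)\,d\nu(p)\,d\nu(q)\leq\eta\coloneqq8n\sqrt{2/(a-1)}.
\end{equation}
Fix \(i\geq2\), and fix non-zero values, of modulus less than \(r\), for the coordinates other than \(x_i\). The formula \(x_i=rz^{a_i}\) maps the unit disc at most \(a_i\)-to-one into a projective line. The image meets the hyperplanes \(H_j\) only at \(z=0\). On the line, \(\delta(\omega_0+i\partial\bar\partial\psi)\) is a positive measure of mass \(2\pi\delta\). So, on the punctured disc, the pull-back of \(g\) has the form \(\lambda^2|dz|^2\) with
\[
\int\lambda^2\,d\mathcal L\leq2\pi\delta a_i.
\]

Let \(z,z'\) be independent and uniform in the disc. The segment between them almost surely misses \(0\). For each \(t\in[0,1]\), the law of \((1-t)z+tz'\) has density at most \(4/\pi\). Hence the expected \(g\)-length of the image of the segment is at most
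\[
2\cdot\frac4\pi\int\lambda\,d\mathcal L\leq8\sqrt{2\delta a_i}\leq8\sqrt{2/(a-1)}.
\]
Passing from \(p\) to \(q\) by changing one coordinate at a time gives \eqref{eq:avg}.

\step{5} By \eqref{eq:avg}, there is a point \(p\) with \(\nu\big(\bar B(p,4\eta)\big)\geq\frac34\). Together with \eqref{eq:mnu} and \eqref{eq:psi}, this gives
\[
\mm\big(\bar B(p,4\eta)\big)\geq\theta\coloneqq\frac1{18e\,n^2(n+2)^5}.
\]
Let \(V(s)\) be the volume of a ball of radius \(s\) in the hyperbolic space of dimension \(2n\) with \(\Ric=-g\). With \(\kappa\coloneqq(2n-1)^{-1/2}\), we have \(V'/V\leq2n\kappa\coth(\kappa s)\leq2n(1/s+1)\).

Suppose that a point \(q\) satisfies \(R\coloneqq d_g(p,q)\in[8\eta,1]\). Then \(\bar B(p,4\eta)\) is contained in \(\bar B(q,R+4\eta)\setminus B(q,R-4\eta)\). The Bishop--Gromov inequality for orbifolds \cite{Bor} says that \(\mm(B(q,s))/V(s)\) is non-increasing in \(s\). Hence
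\[
\theta\leq1-\frac{V(R-4\eta)}{V(R+4\eta)}\leq\log\frac{V(R+4\eta)}{V(R-4\eta)}\leq\frac{48n\eta}{R}.
\]
Thus \(R\leq R_0\coloneqq48n\eta/\theta\). We have \(R_0\geq8\eta\), and \(R_0<1\) for large \(n\). Since \(P_n\) is connected, it follows that every point lies within \(R_0\) of \(p\). Finally, \(R_0\leq Cn^9(a-1)^{-1/2}\), and \eqref{eq:syl} concludes the proof.
\end{proof}

\end{document}
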